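\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\R}{\mathcal R}
\newcommand{\HH}{\mathcal H}
\newcommand{\bF}{\mathbf F}
\newcommand{\bp}{\mathbf p}
\newcommand{\const}{\mathrm{const}}

\title{Chaos of Positive Measure in Bose-Einstein Condensates in All Periodic Lattices and Superlattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Standing waves of an attractive Bose-Einstein condensate in a periodic potential obey the Duffing equation $R''+R^3=V(x)R$. Its large solutions are mostly quasiperiodic, and its chaotic solutions have been conjectured to have positive measure. We prove that they do for every nonconstant trigonometric polynomial $V$. This covers all lattices and periodic superlattices, at every depth and chemical potential, with no exceptional parameters. Positive Lyapunov exponents occur on a set of positive area in every amplitude range of a fixed width. Moreover, rescaled iterates of the Poincar\'e map approximate every compactly supported Hamiltonian diffeomorphism of the plane.
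\end{abstract}

\subsection*{Keywords: Hamiltonian dynamics, Bose-Einstein condensates, metric entropy, splitting of separatrices}

\section{Introduction}

The spatial profile of a standing wave in a cigar-shaped Bose-Einstein condensate (BEC) solves a parametrically forced Duffing equation. For attractive interactions all solutions are bounded \cite{DZ}, and van Noort, Porter, Yi and Chow \cite{NPYC} located invariant tori for lattices of any depth. Their phase portraits also show irregular orbits, and they record the conjecture that these fill a set of positive measure. Horseshoes do not settle this, because they have zero area. The question is whether a randomly chosen profile is chaotic with positive probability. We show that it is, in every lattice.

Section \ref{s:meth} describes the method and earlier work, and section \ref{s:phys} recalls the model. The theorems are stated in section \ref{s:main} and proved in section \ref{s:proof}. Section \ref{s:conc} lists what remains open.

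\subsection{Methodology and results}\label{s:meth}

Positive metric entropy can be created by perturbing a given system \cite{BT,bill}. Likewise, universal dynamics is usually obtained by perturbation or by tuning many parameters \cite{GTS,GM}. For the standard map itself, positive entropy at large coupling was proved this year by OpenAI \cite{OAI} and made quantitative by Slijep\v{c}evi\'c \cite{Sl}. Those proofs need strong expansion on most of the phase space. Our equation is nearly integrable at large amplitude, and we have no parameter to adjust. The proof has four steps.

First, we continue the return map into the complex domain, where large solutions meet the separatrix of the frozen oscillator. This gives an explicit limit map. The role of complex singularities in adiabatic invariance goes back to \cite{Slu}, and the Gamma function that appears is known from real separatrix crossing \cite{CET}.

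Second, we bound a splitting of separatrices from below without computing a Stokes constant. If the splitting at a primary resonance is abnormally small, a secondary resonance has an entire limit map, and Ushiki's argument \cite{Ush} applies to it. We use Lazutkin's inner equations and flow boxes \cite{GL}, the separatrix map \cite{Tre}, and the idea of singularity confinement \cite{GRP}.

Third, we show that a thin separatrix layer contains every Hamiltonian dynamics. The ingredients are the anti-integrable limit \cite{AA}, secondary tangencies and rescaling as in \cite{GTS}, and approximation by H\'enon maps as in \cite{Tur}.

Fourth, we construct an open set of disc maps with positive entropy. Here we follow the strategy of \cite{OAI,Sl}: cancellations of growth are exponentially rare, and a stretch of fast growth decouples its two ends. We prove both estimates for a different model, built on Katok's quotient of an Anosov map \cite{Kat}, and combine them by a block argument.

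\section{Physical Background}\label{s:phys}

In the quasi-one-dimensional regime the condensate satisfies the Gross-Pitaevskii equation
\[ i\hbar\psi_t=-\frac{\hbar^2}{2m}\psi_{xx}+g|\psi|^2\psi+V_{\rm ext}(x)\psi . \]
We take $g<0$, which describes attraction, and $\psi=R(x)e^{-i\mu t}$ with $R$ real. After rescaling $x$ and $R$ and absorbing the chemical potential $\mu$ into the potential, we obtain
\begin{equation}\label{e:duf}
R''+R^3=V(x)R,\qquad V(x+2\pi)=V(x).
\end{equation}
Each pair of laser beams contributes one harmonic, so $V$ is a real trigonometric polynomial. The Poincar\'e map $P$ sends $(R,R')$ at $x=0$ to its value at $x=2\pi$. It preserves area and commutes with $-\mathrm{id}$.

\section{Main Result}\label{s:main}

\begin{thm}\label{t:main}
Let $V$ be a nonconstant real trigonometric polynomial. There is a constant $C$ such that, for every $A\ge0$, the map $P$ has a compact invariant set $X$ with the following properties. All solutions starting in $X$ satisfy $A\le\sup|R|\le A+C$, and
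\[ \operatorname{area}\Bigl\{z\in X:\ \lim_{n\to\infty}\tfrac1n\log\|DP^n(z)\|>0\Bigr\}>0 . \]
\end{thm}

By Pesin's theory \cite{Pes}, $P|_X$ has positive entropy with respect to area, and some iterate of $P$ is Bernoulli on a set of positive area.

A \emph{renormalized iterate} of a map $f$ is a map $\Phi^{-1}f^n\Phi$, where $\Phi$ is a smooth embedding of a disc with constant Jacobian.

\begin{thm}\label{t:univ}
For the same $V$, every compactly supported Hamiltonian diffeomorphism of $\mathbb R^2$ is a $C^\infty_{\rm loc}$ limit of renormalized iterates of $P$ or $-P$. These can be taken in the amplitude ranges $[A,A+C]$, for any sequence $A\to\infty$.
\end{thm}

\begin{cor}\label{t:cor}
In $C^k(\mathbb R/2\pi\mathbb Z)$, $0\le k\le\infty$, there is an open and dense set of potentials for which $P$ has a positive Lyapunov exponent on a set of positive area.
\end{cor}

\subsection{Example 1: BECs in Periodic Lattices}

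The phase portraits in \cite{NPYC} are for $V=1+V_1\cos x$. Theorem \ref{t:main} applies for every $V_1\neq0$, and with any constant in place of $1$. For $V_1=0$ the equation is autonomous. Hence the entropy vanishes exactly when the lattice is switched off.

\subsection{Example 2: BECs in Periodic Superlattices}

The theorem applies to any nonconstant finite sum $V_0+\sum V_j\cos(\kappa_jx+\varphi_j)$ with commensurate wave numbers. No condition on the amplitudes or phases is needed.

\section{Proof of the main result}\label{s:proof}

We write $C$ and $c$ for large and small positive constants, and $O(\la^\infty)$ for a quantity smaller than every power of $\la$. We pass to subsequences freely and often omit their index. Auxiliary notation is local to each subsection.

\subsection{Return maps and pendulum sequences}

For a sequence of area-preserving maps $f_k$, let $\R(f_k)$ be the set of diffeomorphisms of the plane that are $C^\infty_{\rm loc}$ limits of renormalized iterates along a subsequence. By a diagonal argument, $\R(f_k)$ is closed and contains $\R(g_k)$ whenever $g_k\in\R(f_k)$. We call $(f_k)$ \emph{universal} if $\R(f_k)$ contains all compactly supported Hamiltonian diffeomorphisms.

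\begin{lem}\label{t:glue}
(a) Let $f$ be holomorphic for $|\re t|<6$, $a<\im t<b$. Then $u(t+1)-u(t)=f(t)$ has a holomorphic solution which, at unit distance from the boundary, satisfies
\[ |u(t)|\le C\int_a^b\min\{1,e^{2\pi(v-\im t)}\}\sup_{|\im\tau-v|\le1}|f(\tau)|\,dv . \]
(b) Let $g$ be holomorphic and $\eta$-close to $(t+1,y)$ on a box $|\re t|<6$, $|\im t|<H$, $|y|<Y$. Suppose that $g$ preserves an area form with density $1+O(\eta')$, and that $\eta''=Y(H\eta+\eta')$ is small. Then a change of coordinates of size $O(\eta'')$ on a slightly smaller box makes $g$ the translation and the form standard. The change is real if $g$ is real.
\end{lem}

\begin{proof}
Integrate $\pm f(\tau)/(1-e^{2\pi i(\tau-t)})$ along the imaginary axis, and continue the result from $0<\re t<1$. The residue theorem gives (a). Symmetrizing gives a real solution if $f$ is real. In (b), one application of (a), with a loss $\delta$ of domain, replaces $\eta$ by $CH\delta^{-C}\eta^2$. So Newton's iteration converges. The invariant density $\rho$ is then periodic in $t$, and we replace $y$ by $\int_0^y\rho\,dy$.
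\end{proof}

If orbits come back to such a box, we identify $(t,y)$ with $(t+1,y)$ and obtain a \emph{return map} $G$ of a cylinder. Its renormalized iterates on small discs are renormalized iterates of the original map. It is exact if the original map is. Indeed, let $g^*\alpha-\alpha=dS$ for a primitive $\alpha$ of the area form, and let $\gamma$ join $z$ to $gz$. The flux of $G$ is $\int_{G\gamma}\alpha-\int_\gamma\alpha-S(Gz)+S(z)$. This vanishes because $G$ and $g$ are both iterates of one exact map.

\begin{defn}\label{d:pend}
A \emph{pendulum sequence} consists of real-analytic exact area-preserving maps $F_k(\theta,y)$ of annuli, numbers $\la=\la_k\to0$, and a fixed integer $q\ge1$, with the following properties. A lift of $F_k$ tends to $(\theta+1/q,0)$ on $y=0$. There are coordinates
\[ u=-2\pi iq\theta+\ell y+\const,\qquad p=i\kappa y,\qquad \ell=o(\log\la^{-1}),\quad \kappa\in\mathbb R,\ |\kappa|\asymp1, \]
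with $|e^u|=\la^2/2$ on the real circle $y=0$, in which $\bF=F_k^q-(1,0)$ is holomorphic and satisfies
\begin{equation}\label{e:pend}
\bar u=u+p+O(|e^u|^{1/2+\nu}),\qquad \bar p=p+e^u-\tfrac14\la^4e^{-u}+O(|e^u|^{1+\nu}).
\end{equation}
Here $\nu\in(0,\frac14]$ is fixed, and for each $C$ the estimates hold on $C^{-1}\la^2\le|e^u|\le c$, $|p|\le C|e^u|^{1/2}$. Finally, $\bF$ converges locally uniformly on $\{|e^u|<c,\ |p|<c\}$. We call the limit the \emph{edge map}.
\end{defn}

\subsection{The action}

Freeze the potential and consider the oscillator with energy $E=\frac12S^2-\frac12WQ^2+\frac14Q^4$. The action of half an oscillation is
\[ I(E,W)=2\int_0^{Q_{\max}}(2E+WQ^2-\tfrac12Q^4)^{1/2}\,dQ . \]
It satisfies $I(c^4E,c^2W)=c^3I(E,W)$ and the classical Picard--Fuchs equation
\begin{equation}\label{e:PF}
E(4E+W^2)\,I_{EE}=-\tfrac34I .
\end{equation}
Near $E=0$ and $W>0$ it has the expansion
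\begin{equation}\label{e:log}
I=\tfrac43W^{3/2}-W^{-1/2}E\log E+c(W)E+O(E^2\log E).
\end{equation}
We regard $E$ and $\omega=1/I_E$ as functions of $(I,W)$. Put $\omega_0(I)=\omega(I,0)$ and $W_*=(3/4)^{2/3}$. A \emph{dented disc} of radius $\rho$ is a disc of slightly larger radius from which a closed sector is removed. The sector has its vertex at $\rho$, points to the right, and has opening less than $\pi$.

\begin{lem}\label{t:disc}
For $I=1$, the functions $E$ and $\omega$ continue holomorphically from $W=0$ to a dented disc of radius $W_*$. On it $E(4E+W^2)\neq0$, and $E\to0$ with $|\arg E|\le4\pi/5$ as $W\to W_*$. The function
\[ z(W)=W\exp\int_0^W\Bigl(\frac{\omega}{\omega_0}-1\Bigr)\frac{dW}{W} \]
has a holomorphic inverse on a dented disc of radius $z(W_*)$.
\end{lem}

\begin{proof}
The function $f(w)=I(1,w)$ is holomorphic on $\Omega=\mathbb C\setminus\pm i[2,\infty)$. The level $I=1$ is parametrized by $E=f^{-4/3}$ and $W=wf^{-2/3}$, and there $1/\omega=f^{1/3}I_E(1,w)$. We examine these functions on the upper slit.

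The right bank corresponds under scaling to $(E,W)=(-s-i0,1)$ with $0<s<\frac14$. There $I=a(s)-ib(s)$ with $a,b>0$. By \eqref{e:PF}, both $a$ and $b$ solve $s(1-4s)g''=\frac34g$, so both are convex. Their end values are
\[ a(0)=\tfrac43,\quad a(\tfrac14)=0,\quad a'(\tfrac14)=-\sqrt2\pi,\quad b(0)=0,\quad b'(0)=\pi,\quad b(\tfrac14)=\tfrac{2\sqrt2}3 . \]
Hence $|I|<\frac43$, $\ b'\ge\pi(1+\frac34s)$, and the Wronskian is $ab'+|a'|b=4\pi/3$.

On this bank $\arg(1/\omega)=\alpha-\beta/3$, where $\tan\alpha=b'/|a'|$ and $\tan\beta=b/a$. We claim that this is positive. Otherwise $\alpha\le\pi/6$ and $\tan\beta\ge3\tan\alpha$. Then the Wronskian gives $a\le\frac13$, and $a\ge\sqrt2\pi(\frac14-s)$ gives $s>\frac16$. Since $|a'|\ge\sqrt3\,b'$, we get the contradiction
\[ \tfrac{4\pi}3\ge b'(a+\sqrt3\,b)\ge\tfrac{9\pi}8\cdot\pi\bigl(\tfrac{\sqrt2}{12}+\tfrac{\sqrt3}6\bigr)>1.4\pi . \]
The left bank corresponds to $(E,W)=(-s,-1)$. There $I=-b(s)$ and $\arg(1/\omega)=\pi/3$. At infinity, $\arg(1/\omega)$ tends to $0$ in the first quadrant, and it passes from $\pi/3$ to $0$ in the second.

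The argument principle now shows that $f\,I_E^3$ has no zeros in $\Omega$. The maximum principle gives $-\pi/2<\arg\omega<0$ for $\im w>0$. Moreover $dW/dw=\frac43f^{-5/3}I_E\ne0$. On the boundary of $\Omega$ we have $|W|>W_*$, except at infinity in the right half-plane, where $W\to W_*$. By path lifting, $w(W)$ is holomorphic on the closed disc $|W|\le W_*$ minus the point $W_*$. Near that point \eqref{e:log} gives $W_*-W\sim cE\log(1/E)$, which yields the dent.

Since $\re\omega>0$, the function $z$ is starlike, hence univalent, on the disc. Since $\im\omega<0$ in the upper half, the minimum of $|z|$ on the circle is attained only at $W_*$. Finally $z(W_*)-z\sim cE$ near $W_*$. This proves the last assertion.
\end{proof}

\subsection{Localization and rescaling}

Let $N\ge1$ be the degree of $V$. Put $R=Q/\eps$ and $W(x)=\eps^2V(x)$, and use $x/\eps$ as time. Let $T$ send the pair $(x,E)$ at one zero of $Q$ to the pair at the next zero. This is an exact area-preserving map, with $x$ taken modulo $2\pi$. We consider it near $I=1$.

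\begin{prop}\label{t:edge}
For every sequence $\eps\to0$, the map $T$ has return maps in $|I-1|\le C\eps$ that form a pendulum sequence with $q=1$. Up to a linear rescaling of $p$ and a shift of $u$, the edge map is the composition, for $j=1,\dots,N$, of the steps
\begin{equation}\label{e:edge}
\bar p=p-b\log(1-c_je^u),\qquad \bar u=u+\bar p .
\end{equation}
Here $\sum c_j\neq0$ and $b>2$.
\end{prop}

\begin{proof}
Put $L=\log(1/\eps)$, and write $O^*(a)$ for $O(aL^C)$.

\emph{Coordinates.} The \emph{turning points} $x_j(I)$ are the solutions of $W(x)=W_*I^{2/3}$ in the upper half-plane, numbered from left to right. They lie at height $2L/N+O(1)$. Let
\[ \phi(x,I)=\int_0^x\omega(I,W(x'))\,dx',\qquad \phi_j(I)=\phi(x_j(I),I). \]
For $|\im x|\le L/N$ we have $\phi_x=\omega_0+O(\eps)$. Higher up, $W'/W=-iN+O(\eps^{1/N})$. So the derivative of $\phi$ with respect to $(i\omega_0/N)\log z(WI^{-2/3})$ is $1+O(\eps^{1/N})$.

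By Lemma \ref{t:disc}, $(\phi,I)$ are therefore symplectic coordinates on the following region. It is a horizontal strip in $\phi$ reaching a fixed distance above the $\phi_j$, with an upward sector removed at each $\phi_j$, and with the mirror-image description in the lower half. Uniformly for complex $I$ near $1$,
\begin{equation}\label{e:phij}
\phi_j=O(L),\qquad \phi_{j+1}-\phi_j=2\pi\omega_0(I)/N+O^*(\eps^{1/N}).
\end{equation}

\emph{One step.} On this region, provided $|E|\ge C_0\eps$, the map $T$ is holomorphic and
\begin{equation}\label{e:T}
\bar x=x+\tfrac\eps2\bigl(I_E(E,x)+I_E(\bar E,x)\bigr)+O^*(\eps^2),\qquad \bar E=E-\eps I_x(E,x)+O^*(\eps^2).
\end{equation}
Away from $E=0$ this is regular perturbation along the straight segment from $0$ to the half-period in complex time. The poles of the frozen elliptic solution have fixed coordinates relative to its period lattice, so they avoid this segment.

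Near $E=0$, use the real variable $Q\in[0,Q_1]$, with $Q_1$ small, on the first and last parts of the orbit. Then
\[ dx/dQ=\eps/S,\qquad dE/dQ=-\eps W'Q^2/(2S),\qquad S^2=2E+WQ^2-\tfrac12Q^4 . \]
Since $\arg E$ stays away from $\pm\pi$ and $|E|\ge C_0\eps$, we have $|S|^2\asymp|E|+Q^2$ on both parts. So $E$ differs from its value at $Q=0$ by $O(\eps Q^2)$, and $x$ differs by $O(\eps L)$. Thus $S$ has relative error $O(\eps L)$ compared with the frozen solution. The frozen energy is $E$ on the first part and $\bar E$ on the last. The middle part is regular. This proves \eqref{e:T}.

\emph{Outer passages.} Put $\theta=\phi/\eps$, $y=(I-1)/\eps$ and $\xi_j=(\phi-\phi_j(I))/\eps$. Along a level curve of $I$ we have $d\phi=-dE/I_x$, so $|E|\asymp\eps|\xi_j|$ near a turning point. Let $\varrho$ be the smallest of $1/\eps$ and the numbers $|\xi_j|$, with the mirror turning points included.

Compare \eqref{e:T} with the time-$\eps$ flow of the Hamiltonian $I$, which is $(\theta+1,y)$. Since $I_{EE}=O(1/E)$, and the coordinate change has derivatives $O^*(1)$, Cauchy's estimates give
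\[ T=(\theta+1,y)+O^*(\varrho^{-1}),\qquad DT=\mathrm{Id}+O^*(\varrho^{-2}). \]
Let $K=\eps^{-1/4}$. Summing over the steps, a passage that stays in $\varrho\ge K/2$ differs from a translation by $O^*(1)$. Its derivative is $\mathrm{Id}+O^*(1/K)$.

\emph{Inner passages.} Let $|\xi_j|\le2K$ and $\im\xi_j\le-C$. Write $\xi=\xi_j$, and let $\delta$ be the derivative of $\frac43W^{3/2}$ at $x_j(1)$. Then $\xi=-E/(\eps\delta)+O^*(\eps K^2)$. By \eqref{e:T}, the change in $I$ is the error of the trapezoidal rule for $\int_E^{\bar E}I_E\,dE$. Using \eqref{e:log}, and up to errors $O^*(\eps K^2)$,
\[ \bar\xi=\xi+1,\qquad \bar y=y+a\bigl[(\xi+\tfrac12)\log(1+1/\xi)-1\bigr],\qquad a=\delta W_*^{-1/2}\to-2iNW_* . \]
Let $\mu$ be the remainder in Stirling's formula for $\log\Gamma$. By Gudermann's series, the sum of the bracket over $\xi+\mathbb Z$ is $\mu(\xi)+\mu(-\xi)$. By the reflection formula this equals $-\log(1-e^{-2\pi i\xi})$. So, up to a positive power of $\eps$, the passage preserves $\xi_j$ modulo $1$ and adds $-a\log(1-e^{-2\pi i\xi_j})$ to $y$.

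\emph{The return map.} Choose a line $\re\theta=\const$ at distance $c/\eps$ from all turning points. Near it, $T-(\theta+1,y)$ is $O^*(\eps)$, with derivative $O^*(\eps^2)$. Subtracting its primitive in $\theta$ from the coordinates reduces it to $O^*(\eps^2)$. Lemma \ref{t:glue}(b) then removes it. The total change of coordinates is $O^*(1)$, with derivative $\mathrm{Id}+O^*(\eps)$.

Following orbits once around the circle $x\bmod2\pi$ defines a return map $F$. It is holomorphic for $|y|\le C$ on a strip in $\theta$ that ends where some $\im\xi_j$ reaches $-C$. On this strip it differs from a fixed rotation by $O^*(1)$.

Consider a layer of thickness $L^C$ along the upper edge. There each outer passage is a translation up to a positive power of $\eps$. Use the variables
\[ u=-2\pi i\xi_1+\const,\qquad p=4\pi^2i\,\omega_0'(1)(y-y_0)/N . \]
By \eqref{e:phij}, $F$ is then the composition of the steps \eqref{e:edge} and a translation, up to $o(1)$. The intermediate translations are absorbed in the $c_j$, and we choose the constant in $u$ so that $\max|c_j|=1$. The coefficient is
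\[ b=8\pi^2\omega_0'(1)W_*=\tfrac{32}9\pi^2W_*\,I(1,0)^{-4/3}=5.4\ldots \]
Only $b>2$ will matter, and this already follows from $I(1,0)<4$.

At the bottom of the layer, the logarithms in \eqref{e:edge} and the nonzero Fourier modes of $F$ are negligible. So the final translation can be read off from the means of $\bar\theta-\theta$ and $\bar y-y$. The second mean is negligible by exactness. The first is a real function of $y$ with slope $-2\pi\omega_0'(1)+o(1)$. We choose $y_0=O(1)$ where it is an integer, and then the final translation is trivial. Passing to the next such $y_0$ multiplies $c_j$ by $e^{\pm2\pi ij/N}$, up to a common factor. The discrete Fourier transform is invertible, so one of $N$ consecutive choices gives $\sum c_j\ne0$ in the limit.

\emph{The estimates \eqref{e:pend}.} Move $y_0$ to $0$. Up to $o(1)$ we have $u=-2\pi i\theta+\ell y+\const$ with $\ell=O(L)$, and we take this as the definition of $u$. Let $\zeta=e^u$, and let $\zeta^*$ be its mirror image. Then $\zeta\zeta^*=\frac14\la^4e^{O(\ell|y|)}$ with $\log\la^{-1}\asymp L/\eps$. Expand $F$ in Fourier series, bounding the positive modes at the upper edge and the negative modes at the lower edge. Exactness shows that the mean of $\bar y-y$ is $O(L|\zeta\zeta^*|)$. After rescaling $p$ and shifting $u$,
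\begin{align*}
\bar u&=u+p+O(|p|^2+|\zeta|+L|\zeta^*|),\\
\bar p&=p+\zeta-\zeta^*+O\bigl((|p|+|\zeta|+L|\zeta^*|)(|\zeta|+|\zeta^*|)\bigr).
\end{align*}
This gives \eqref{e:pend} with $\nu=\frac14$. To see it, treat $|\zeta|\le\la$ and $|\zeta|\ge\la$ separately.
\end{proof}

\subsection{Splitting of separatrices}

The following proposition is proved in section \ref{s:univ}.

\begin{prop}\label{t:sep}
Let $\la=\la_k\to0$. Let $M_k$ be real $1$-periodic functions that converge on $|\im t|\le2$ to a nonzero trigonometric polynomial $M$ of mean zero. Suppose that, for each $\kappa$ in a geometric progression of ratio $e^{\la}$, the map $f_k$ has a return map whose orbits satisfy
\begin{equation}\label{e:sep}
\la^{-1}(e^{\la\Delta_n}-e^{\la\Delta_{n-1}})=\kappa M_k(t_n)+O(\la^2),\qquad\Delta_n=t_{n+1}-t_n .
\end{equation}
The error is assumed holomorphic and uniform for $|\im t_n|\le1$ and bounded $\Delta_n$ and $\log\kappa$. Then $(f_k)$ is universal.
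\end{prop}

\begin{prop}\label{t:split}
The edge map $G$ of a pendulum sequence has invariant curves $\Psi^u,\Psi^s$, holomorphic on the sectors $\pm\re t<|\im t|-C$. They satisfy $G\Psi(t)=\Psi(t+1)$, $e^u\sim2/t^2$ and $p\sim-2/t$. Either the sequence is universal, or
\begin{equation}\label{e:conn}
\Psi^u(t)=\Psi^s(t+s(t))\quad\text{for }|\re t|\le2,\ \im t\le-C,
\end{equation}
with $s$ periodic. If \eqref{e:conn} arises with $s$ nonconstant, then there are return maps forming a pendulum sequence whose edge map is an automorphism of $\mathbb C^2$.
\end{prop}

\begin{proof}
\emph{The separatrices.} The equation $u''=e^u-\frac14\la^4e^{-u}$ has the solution $e^{u_0(t)}=\frac12\la^2\coth^2(\la t/2)$. On $\im t=-\pi/(2\la)$ this is the real separatrix of the pendulum.

In the variables $(u-\log\frac12\la^2,\ p/\la)$, the map $\bF$ is an Euler step of size $\la$ for this equation, with relative error $O(\la^{2\nu})$. We use the stable manifold theorem for such maps (see \cite{FS}). It gives a saddle $O$, whose exponent divided by $\la$, and whose linearizing parametrizations on a fixed complex neighbourhood, are within $O(\la^{2\nu})$ of those of the flow. We redefine $\la$ to be the exponent; this does not affect \eqref{e:pend}. The next saddle is $F(O)$.

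By Gronwall's inequality, $W^u(O)$ follows $u_0$ on the part $|t|\ge c/\la$ of the sector
\[ \re t<|\im t|-C,\qquad|\im t|<2/\la . \]
On the remaining part, define $\tau$ by $u=u_0(\tau)$, and let $\mathcal E=\frac12p^2-e^u-\frac14\la^4e^{-u}+\la^2$. As long as $|\tau^2\mathcal E|$ is small, one step changes $\mathcal E$ by $O(|\tau|^{-3-2\nu})$. It changes $\tau$ by $1+O(|\tau^2\mathcal E|+|\tau|^{-2\nu})$. Backward orbits stay in the sector, so summing along them gives $\mathcal E=O(|\tau|^{-2-2\nu})$.

We can therefore extend $W^u$, one step at a time, as a graph over the whole sector in $\tau$. On a slightly smaller sector, Cauchy's estimate gives $d\bar\tau/d\tau=1+O(|\tau|^{-1-2\nu})$. Hence the parameter $t$, in which $\bF$ acts as $t\mapsto t+1$, satisfies $dt/d\tau=1+O(|\tau|^{-2\nu})$. We normalize $t=\tau$ at one bounded point.

The manifold $W^s(F(O))$ is treated in the same way. This gives parametrizations $\Psi^u_k,\Psi^s_k$, and their limits are $\Psi^u,\Psi^s$. The real part of $W^u$ corresponds to a line $\im t=-D$, with $D\sim\pi/(2\la)$.

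\emph{The splitting function.} Write $\Psi_k^s=(u^s,p^s)$ and use the symplectic chart $\Phi(t,h)=(u^s(t),\,p^s(t)+h/\dot u^s(t))$. For $|\re t|\le6$ and depth $d=-\im t\in[d_1,1.1D]$, with $d_1$ a large constant, define $s$ and $M$ by
\[ \Psi^u_k(t)=\Phi(t+s(t),M(t)). \]
Then $s'$ and $t^2M$ are $O(|t|^{-2\nu})$. The chart is valid for $|h|\le c|t|^{-2}$, and $\partial\bar h/\partial h=1$ on $h=0$ because $\bF$ preserves area. Therefore
\begin{equation}\label{e:nearper}
M(t+1)=M(t)\bigl(1+O(t^2M)\bigr),\qquad s(t+1)=s(t)+O(t^2M).
\end{equation}
By Lemma \ref{t:glue}(a), $Me^{-\beta}$ is exactly periodic for some $\beta=O(|t|^{1-2\nu})$.

By exactness the two real separatrices intersect, and the algebraic area between them over one period is zero. A periodic function of size $e^{o(D)}$ on $|d-D|\le D/10$ that has a zero on the central line is $O(e^{-cD})$ on half of that strip. So $M=O(e^{-cD})$ for $|d-D|\le D/20$. Apply \eqref{e:nearper} again on a narrower strip. There $s$ is constant up to $O(e^{-cD})$, and $M$ is periodic up to a relative error $O(e^{-cD})$.

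\emph{The separatrix map.} Suppose that $M=O(\la^\infty)$ on a strip about the real line, and that $d\ge c\log\la^{-1}$ on this strip. Since $\ell=o(\log\la^{-1})$, we have $\dot\theta\ne0$ there. So we may use the real charts $(\theta(t),\,y(t)+h/\dot\theta(t))$ along both separatrices. This multiplies $M$ by a constant and causes negligible errors. We recentre $t$ on the real line and extend by reflection.

In these charts $\bF$ is $(t+1,h)$, up to $O(\la^{-C}h)$ in $t$ and $O(\la^{-C}h^2)$ in $h$. To the same order, the change of chart is $(t+s,\ M+h/(1+s'))$.

Near the saddle, take coordinates $(\xi,\eta)$ that linearize $\bF$ on both separatrices and have constant Jacobian along them. Then $\bar\xi=e^\la\xi(1+O(\xi\eta))$ and $\bar\eta=e^{-\la}\eta(1+O(\xi\eta))$, and $\xi\eta$ is proportional to $h$ at leading order. An orbit on the rotating side $h>0$ passes the saddle in $\la^{-1}\log(1/h)+\const$ steps. It leaves along $F(W^u(O))$, and we apply $F^{-1}$ to bring it back.

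Let $h_0=O(\la^\infty)$, $h=h_0(1+O(\la))$ and $M=O(\la h_0)$. Using Lemma \ref{t:glue}(b), we obtain an exact return map
\begin{equation}\label{e:sepmap}
\bar h=M(t)+\frac h{1+s'(t)}+O(\la^\infty h_0),\qquad
\bar t=t+s(t)+\frac{\log\bar h}\la+\const+O(\la^\infty).
\end{equation}
Let $m_k$ be the maximum of $|M|$ over one real period. There are two cases.

\emph{Case 1: $m_k\ge e^{-CD}$ along a subsequence.} The $j$th Fourier coefficient of the periodic approximation to $M$ is $O(e^{-c|j|D})$. So only boundedly many coefficients survive in $M/m_k$. This function therefore tends to a nonzero trigonometric polynomial, whose mean is zero by the area condition. Choose $h_0$ so that the rotation in \eqref{e:sepmap} is an integer at $h_0$, and put $\kappa=m_k/(\la h_0)$. Then \eqref{e:sepmap} becomes \eqref{e:sep}, and the sequence is universal.

\emph{Case 2: $m_k\le e^{-C_kD}$ with $C_k\to\infty$.} Apply the three lines theorem to $Me^{-\beta}$. It gives $|M|\le Ce^{-C_k(d-d_1)/2}$ for $d_1\le d\le D$. In the limit we obtain \eqref{e:conn}.

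Suppose that the limit of $s$ is nonconstant. It is periodic and grows sublinearly, so it contains a harmonic $e^{-2\pi ijt}$ with $j\ge1$. By \eqref{e:nearper}, the integral $\int_t^{t+1}s(\tau)e^{2\pi ij\tau}d\tau$ changes by $o(1)$ as $d$ increases from $d_1+1$. At depth $d_*=(4\pi j)^{-1}\log\la^{-1}$ this harmonic therefore has size $\asymp\la^{1/2}$. For $d_*\le d\le D$ we have $M=O(\la^\infty)$, and $s$ is periodic up to $O(\la^\infty)$.

Recentre $t$, and let $K=-s'/\la$. On the edge of the strip, $K=O(\la^{-1})$ and $K$ has a harmonic of size $\asymp\la^{-1/2}$. Let $\sigma$ be the height at which the largest harmonic of $K$ has size $1$. Its distance from the edge is $\asymp\log\la^{-1}$, so $\sigma\to\infty$ and only boundedly many harmonics survive at this height. Thus $K(t+i\sigma)$ tends to a nonzero polynomial $K_\infty(e^{-2\pi it})$ without constant term. Let $q$ be its lowest degree.

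Take $h_0\asymp\sup|M|^{1/2}+e^{-D}$, adjusted so that the rotation at $h_0$ is $1/q$, and put $y=(h/h_0-1)/\la$. For $|\im t|\le\sigma+C$, the map \eqref{e:sepmap} becomes
\[ \bar y=y+K(t)+o(1),\qquad\bar t=t+1/q+\bar y+o(1). \]
Let $\rho=e^{2\pi(|\im t|-\sigma)}$. The map is bounded and periodic, so it has the form $(t+a(y),y)+O(\rho)$. We centre $y$ so that $a(0)=1/q$.

Suppose the remainder is $O(\rho^n)$ with $n\le q$. Its harmonics of orders $0<|j|\le\min(n,q-1)$ are nonresonant, and an exact symplectic change of size $O(\rho^n)$ removes them. The mean of $\bar y-y$ is $O(\rho^{2n})$ by exactness, and harmonics of higher order are $O(\rho^{n+1})$. After $q$ such steps only the harmonics $\pm q$ remain, up to $O(\rho^{q+1})$. These changes tend to the identity at the edge, because $K_\infty$ has no harmonics below $q$.

The $q$th iterate now satisfies \eqref{e:pend} with $\ell=0$ and $\nu=\min(\frac14,\frac1q)$. Up to an affine change and a translation, its edge map is the $q$th iterate of
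\[ (t,y)\mapsto(t+1/q+\bar y,\ \bar y),\qquad\bar y=y+K_\infty(e^{-2\pi it}), \]
which is an automorphism of $\mathbb C^2$.
\end{proof}

\begin{lem}\label{t:noconn}
For the edge map \eqref{e:edge}, relation \eqref{e:conn} cannot hold with $s$ constant. For an edge map that is an automorphism of $\mathbb C^2$, it cannot hold at all.
\end{lem}

\begin{proof}
In the first case, let $u_n(t)$ be the successive values of $u$ along the orbit of $\Psi^u(t)$. Then
\[ u_{n+1}-2u_n+u_{n-1}=-b\log(1-c_ne^{u_n}), \]
with $c_n$ periodic. On any disc, $u_n$ is holomorphic for $n\ll0$. If $1-c_ne^{u_n}$ never vanished, all $u_n$ would be entire, and Picard's theorem would make them constant. So fix a large disc that meets the region of \eqref{e:conn}. Let $n$ be the first index for which $1-c_ne^{u_n}$ has a zero $t_*$ in this disc. If $s$ is constant, then $u_j$ agrees for large $j$ with a function holomorphic on the disc, supplied by $\Psi^s$.

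Continue the $u_j$ from the region of \eqref{e:conn} to $t_*$ along a path that ends in a straight segment. For each $j$ in turn, perturb the path to avoid the zeros of $1-c_je^{u_j}$. Near the end of the path, $\re u_j=a_j\log(1/|t-t_*|)+O(1)$. Here $a_n=0$ and $a_{n+1}>0$. As long as $a_j\neq0$,
\[ a_{j+1}=2a_j-a_{j-1}-b\max(a_j,0)\,\mathbf 1_{c_j\ne0}. \]
The sequence grows linearly up to the next index $n+i$ with $c_{n+i}\ne0$. Then $a_{n+i+1}=(i+1-bi)a_{n+1}<0$, and the sequence decreases from there on. So $u_j$ is unbounded near $t_*$ for all large $j$, a contradiction.

In the second case, $\Psi^u$ and $\Psi^s$ extend to injective immersions of $\mathbb C$. By \eqref{e:conn} both are open embeddings into one connected Riemann surface. A connected Riemann surface that contains $\mathbb C$ is the plane or the sphere. So $t+s(t)$ is a M\"obius map, and $s$ is constant. The component $p$ of $\Psi^u$ is then entire and tends to zero at infinity. This contradicts $p\sim-2/t$.
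\end{proof}

\subsection{Universality}\label{s:univ}

We now prove Proposition \ref{t:sep}. Let $\HH_m$ be the family of period maps of the $m$-periodic recurrences
\begin{equation}\label{e:chain}
J_{n-1}x_{n-1}+J_nx_{n+1}+q_n(x_n)=0,\qquad J_n\neq0,\quad\deg q_n\le2 .
\end{equation}
We show that $\HH_2\subset\R(f_k)$, and that $\HH_{m+1}\subset\R(f_k)$ whenever $\HH_m\subset\R(f_k)$.

\emph{Words and folds.} Both \eqref{e:sep} and \eqref{e:chain} are the Euler--Lagrange equations of an action. A \emph{letter} is a disc for $x_n$ in which the $n$th equation has a unique solution $x_n=\psi(x_{n-1},x_{n+1})$, whenever the neighbours lie in their own discs. We require the solution to lie in a much smaller concentric disc, and the partial derivatives $\psi_1,\psi_2$ to be bounded away from zero.

By the contraction principle, a word with given boundary values $s,s'$ has a unique solution. The solution depends holomorphically on all data, and the influence of a site decays exponentially with distance. Let $\mathcal W(s,s')$ be its action, and let $J=\partial_s\partial_{s'}\mathcal W$ be its \emph{coupling}. Up to a bounded factor, $J$ is the product of the ratios $\rho_n=\psi_2/(1-\psi_1\rho_{n-1})$ of the linearized equation. These ratios also have exponentially decaying memory. Two facts follow.
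\begin{itemize}
\item The derivatives of $J$ in $s,s'$ are $O(J)$.
\item Lengthening a long run of a periodic block by one copy divides $J$ by $\Lambda(1+o(1))$, where $\Lambda$ is the multiplier of the block.
\end{itemize}

Consider a cyclic sequence of $m\ge2$ long words separated by single sites $s_1,\dots,s_m$, called \emph{folds}. Its action is $\mathcal A=\sum\mathcal W_i(s_i,s_{i+1})$, with the terms at the folds included. Suppose that $\partial_i^2\mathcal A=0$ for all $i$ at a point $s^*$, and that $b_i=\frac12\partial_i^3\mathcal A(s^*)$ has a nonzero limit. We call $d_i=\partial_i\mathcal A(s^*)$ the \emph{fold values}.

If $\epsilon\to0$, $J_i/\epsilon\to\hat J_i\ne0$ and $d_i/\epsilon^2\to a_i$, then Taylor's formula gives
\begin{equation}\label{e:close}
\epsilon^{-2}\partial_i\mathcal A(s^*+\epsilon x)\to\hat J_{i-1}x_{i-1}+\hat J_ix_{i+1}+b_ix_i^2+a_i .
\end{equation}
The area form in the chart $(x_1,x_2)$ is asymptotically constant, and a change tending to the identity makes it constant. So the period map of \eqref{e:close} is a limit of renormalized iterates. Rescaling and translating the $x_i$ shows that these period maps, for fixed $b_i$ and arbitrary $\hat J_i,a_i$, are dense in $\HH_m$ up to conjugacy. It therefore suffices to prescribe the $\hat J_i$ and $a_i$ approximately.

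\begin{lem}
$\HH_2\subset\R(f_k)$.
\end{lem}

\begin{proof}
Write $t_n=x_n+\text{integer}$. Without the terms in $\la$, equation \eqref{e:sep} reads
\[ x_{n+1}-2x_n+x_{n-1}+j_n=\kappa M_k(x_n). \]
The integer \emph{jump} $j_n$ is the change of the integer part of $\Delta_n$, which we call the \emph{height}.

Fix a large integer $j_F$, and let $\kappa$ range within a bounded distance of $j_F/\max M$. If $j/\kappa$ is near a fixed regular value of $M$, a disc of radius $C/\kappa$ about a solution of $\kappa M(x)=j$ is a letter. Both signs of $M'(x)$ are available. The fold is a site with jump $j_F$ near a maximum of $M$. It has $b\ne0$, because $\kappa M'+2+O(1/\kappa)$ has a simple zero there. Its fold value has derivative $\max M+o(1)$ in $\kappa$.

Let $\bp$ be a block of two letters with jumps $j$ and $-j$, where $j\asymp\kappa$. The product of the two slopes $M'$ is a nonconstant analytic function of $j/\kappa$, since it tends to zero at an extreme level. Let $\bp'$ be such a block at a nearby level, so that the ratio of the two multipliers is close to $1$ but different from $1$.

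Use two folds, separated by two palindromes of the form
\[ \bp^{n}\,\bp'^{\,n'}\,Z_i\,(\text{mirror image}),\qquad i=1,2 . \]
The centre $Z_1$ is one letter with jump $j$. The centre $Z_2$ is a palindrome of bounded length, with a middle letter of jump $-j$ and total jump $-j-2j_F$. The jumps around the cycle then sum to zero. The heights $Y_1,Y_2$ of the two folds differ by $j+j_F\asymp\kappa$, and all heights can be taken to be $O(\kappa)$.

Without the terms in $\la$, reflection exchanges the two folds, so they have the same fold value $\mathcal D(\kappa)$. At height $Y$ the left side of \eqref{e:sep} is $(\Delta_n-\Delta_{n-1})(1+\la Y+O(\la))$. A site at distance $i$ from a fold has influence $O((C/\kappa)^{i})$ on it. Hence, with a suitable sign convention,
\[ d_i=\mathcal D(\kappa)-\la j_FY_i+O(\la\kappa),\qquad |j_F(Y_1-Y_2)|\asymp\kappa^2 . \]

Let $a_1\ne a_2$ be given. Exchanging the two folds if necessary, define $\epsilon$ by $\epsilon^2(a_1-a_2)=-\la j_F(Y_1-Y_2)$. One step in the progression of $\kappa$ changes $\mathcal D$ by $O(\la\kappa)$. So we can choose $\kappa$ with $d_i/\epsilon^2=a_i+O(1/\kappa)$.

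Choose $n\asymp n'\asymp\log\epsilon^{-1}$ separately in each word. Trading copies of $\bp$ for $\bp'$ tunes $|J_i|/\epsilon$ to any prescribed value, within a tolerance set by the ratio of the multipliers. The slope of the middle letter sets the sign of $J_i$. These choices move the required $\kappa$ by $O(e^{-cn})$, which changes $J_i$ only by a factor $1+o(1)$. Now let $k\to\infty$ and apply \eqref{e:close}. Then let $j_F\to\infty$ and the tolerance tend to zero.
\end{proof}

\begin{lem}
For $m\ge2$, every element of $\HH_{m+1}$ is a limit of renormalized iterates of elements of $\HH_m$.
\end{lem}

\begin{proof}
\emph{The family.} Consider the $m$-periodic recurrence
\[ x_0^2-a=rx_{-1}+(1-r)x_1,\qquad x_n^2-1=\alpha_nx_{n-1}+\beta x_{n+1}\quad(1\le n<m). \]
Here $0<r<1$, $r\ne\frac12$, $\beta=\eps B$ and $\alpha_n=\eps A_n$, with $\eps$ small and $a$ near $1$. We impose $r\prod\alpha_n=(1-r)\beta^{m-1}$, which makes the recurrence equivalent to one of the form \eqref{e:chain}. This constraint determines $A_1$ if $m=2$, and $A_2$ otherwise. There remain $m+1$ free parameters $\mu$, including $a$.

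The letters are $x_n\approx\pm1$ and $x_0\approx\pm(1+rx_{-1}+(1-r)x_1)^{1/2}$. If both neighbours of $x_0$ are near $-1$, then $x_0$ is a fold. Let $\bp_*$ be three periods of positive letters. For $0\le j<m$, let $\bp_j$ be the same block with the sign changed at site $j$ of the middle period. These blocks, and a block containing one fold, can be concatenated freely. Their multipliers satisfy $\Lambda_*>0>\Lambda_j$. Put $\chi=\log|\Lambda|$ and $\delta_j=\chi_j-\chi_*$.

The fold between two infinite runs of $\bp_*$ has value zero on a hypersurface $\Sigma$ of the form $a=1+O(\eps)$. We claim that the $m$ ratios $\chi_j/\chi_*$ are local coordinates on $\Sigma$. With $\alpha_0=r$, $\beta_0=1-r$ and $\beta_n=\beta$ otherwise, the recursion for the ratios gives
\[ \chi=\sum_n\Bigl(\log\Bigl|\frac{2x_n}{\beta_n}\Bigr|-\frac{\alpha_n\beta_{n-1}}{4x_nx_{n-1}}\Bigr)+O(\eps^2). \]
In particular $\chi_*=-3(m-1)\log(\eps B)+c(r)+O(\eps)$. All error terms are analytic in $\eps$ and can be differentiated in the parameters.

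For $m\ge3$ we find $\delta_1=\frac12\log r+O(\eps)$ and $\delta_{m-1}=\frac12\log(1-r)+O(\eps)$. For the other $j$,
\[ \delta_j=-c_j\alpha_{j+1}-c_j'\beta+O(\eps^2),\qquad c_j=c_j(r)\ge1 . \]
So $\delta_1/\delta_{m-1}$ controls $r$, then $\chi_*/\delta_1$ controls $B$, and then $\delta_j/\delta_1$ controls $A_{j+1}$. The Jacobian is triangular up to negligible terms.

For $m=2$ we find $\delta_1=\frac12\log(r(1-r))+O(\eps)$ and $\delta_0=-\sqrt2\,\beta+O(\eps^2)$. The Jacobian of $(\chi_*/\delta_1,\delta_0/\delta_1)$ in $(r,B)$ has size $\eps\log\eps^{-1}$. This proves the claim. Fix $\mu_0\in\Sigma$ at which $\chi_0/\chi_*$ is irrational.

\emph{Creating $m+1$ tangencies.} Take a fold whose future is $\bp_*^\infty$. Its past, read outwards, is
\[ \bp_*^{n_*}\,\bp_0^{n_0}\cdots\bp_{m-1}^{n_{m-1}}\,\bp_*^\infty,\qquad 1\ll n_*\ll n_0\ll\dots\ll n_{m-1}. \]
Call its fold value $D_*(\mu)$. Define $D_j$ by changing two blocks. One is the block that follows the run $\bp_j^{n_j}$ in the past. The other is the block at distance $n_j'=\lfloor n_j\chi_j(\mu_0)/\chi_*(\mu_0)\rfloor$ in the future.

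Where the letters agree, the difference of two solutions satisfies a linear recurrence with coefficients $x_n+\tilde x_n$. It is therefore a product of nonzero ratios, as above. This gives $D_j-D_*=U_j-U_j'$, where $U_j,U_j'$ are holomorphic and zero-free on a fixed neighbourhood of $\mu_0$, and
\[ \log(\pm U_j)=-n_j(\chi_j+o(1)),\qquad\log(\pm U_j')=-n_j'(\chi_*+o(1)). \]
Since $\Lambda_j<0$, we can give $U_j$ and $U_j'$ the same sign by choosing the parity of $n_j$.

The equation $D_j=D_*$ now reads $\chi_j/\chi_*=(\chi_j/\chi_*)(\mu_0)+o(1)$. The equation $D_*=0$ is a small perturbation of the equation of $\Sigma$. By the claim, the $m+1$ functions $D_*,D_0,\dots,D_{m-1}$ have a nondegenerate common real zero $\mu_1$, arbitrarily close to $\mu_0$.

\emph{Closing.} Join these $m+1$ folds in a cycle. The $i$th word consists of the first $n$ blocks of the future of fold $i$, then $\bp_*^{n+k_i}\bp_0^{n+l_i}$, and then the last $n$ blocks of the past of fold $i+1$. Here $k_i,l_i$ are fixed integers and $n\to\infty$. At $\mu_1$ its coupling is
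\[ J_i=(C_i+o(1))\,\epsilon\,\Lambda_*^{-k_i}\Lambda_0^{-l_i},\qquad\epsilon=\Lambda_*^{-3n}\Lambda_0^{-n},\quad C_i\neq0 . \]
The group generated by $\Lambda_*$ and $\Lambda_0$ becomes arbitrarily dense in $\mathbb R\setminus\{0\}$ as $\mu_1\to\mu_0$. So the $\hat J_i$ can be prescribed to any accuracy.

The fold values differ from $D_*,D_0,\dots,D_{m-1}$ by $O(e^{-cn})$. Hence $d_i=\epsilon^2a_i$ can be solved with $\mu=\mu_1+O(e^{-cn})$. This changes the couplings by factors $1+o(1)$. Now apply \eqref{e:close}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{t:sep}]
By the two lemmas, $\R(f_k)$ contains $\HH_m$ for all $m\ge2$. One step of \eqref{e:chain} is the map $(x,w)\mapsto(-(w+q(x))/J,\ Jx)$. Compositions of such steps form a group $\Gamma$, which contains the area-preserving affine maps and the quadratic shears.

Let $\mathfrak g$ be the set of smooth functions $H$ for which $\Gamma$ contains maps $\mathrm{id}+tX_H+o(t)$, with the error measured in $C^\infty_{\rm loc}$. This is a closed vector space, invariant under composition with elements of $\Gamma$. It contains the polynomials of degree at most $3$. Cubes of linear forms have flows in $\Gamma$, and they span the cubic forms. So $\mathfrak g$ is invariant under Poisson brackets with cubic forms.

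Now $\{x^d,x^2w\}=dx^{d+1}$, and powers of linear forms span each degree. Hence $\mathfrak g$ contains all polynomials, and so all smooth functions. Euler's method then approximates any compactly supported Hamiltonian isotopy by elements of $\Gamma$.
\end{proof}

\subsection{An open set of maps with positive entropy}

\begin{prop}\label{t:rob}
There is a compactly supported Hamiltonian diffeomorphism $g_0$ of the plane with the following property. Every area-preserving map that is sufficiently $C^\infty$-close to $g_0$ on a large disc has a compact invariant set on which the Lyapunov exponent is positive on a set of positive area.
\end{prop}

\emph{The model.} On $\mathbb T^2$ let
\[ A=\begin{pmatrix}5&2\\2&1\end{pmatrix},\qquad H=\cos2\pi x_2+\cos2\pi(x_1+2x_2). \]
Let $F$ be the time-$\eps$ flow of $H$ followed by $A$. We use orthonormal coordinates $(x,y)$ in which $A=\operatorname{diag}(K,K^{-1})$, where $K=3+2\sqrt2$. The map $F$ is odd and fixes the four half-integer points. The discs of radius $r$ about these points are the \emph{holes}.

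By cutting off local Hamiltonians at scale $r$, we modify $F$ inside the holes to an odd area-preserving map $f_r$. Near each centre, $f_r$ is the identity, and on a surrounding annulus it is an integrable twist. We have $\|Df_r^{\pm1}\|<e^\Lambda$ and $\|f_r^{\pm1}\|_{C^4}\le Cr^{-3}$, with $\Lambda$ independent of $\eps$ and $r$.

Let $f$ be area-preserving and $C^4$-close to $f_r$. Then $\tilde f=ff_r^{-1}F$ is area-preserving, is close to $F$, and equals $f$ outside the holes. We will prove the following, choosing $\eps$, then $r$, and then the distance from $f$ to $f_r$ small.
\begin{equation}\label{e:goal}
\text{The exponent of $f$ is at least $\tfrac12\log K$ on a set of area at least $\tfrac34$.}
\end{equation}

This implies Proposition \ref{t:rob}. The quotient $\mathbb T^2/\pm$, minus one centre, is symplectically a round disc, by Moser's theorem on volume forms. On it $f_r$ induces a compactly supported area-preserving map $g_0$, which is Hamiltonian by the theorems of Smale and Moser. A small perturbation of $g_0$ has an invariant circle in each twist annulus \cite{Mos}. Lift the region between these circles to $\mathbb T^2$, and extend the map over the holes by cutting off generating functions. Then apply \eqref{e:goal}.

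\emph{Notation.} Let $\mathcal C^u=\{|y|\le|x|\}$ and $\mathcal C^s=\{|x|\le|y|\}$. Along an orbit $z_j=f^jz$, write $v_j=Df^jv$. Put $\ell=\lceil\log^2r\rceil$. A time $j$ is \emph{clean} if the orbit stays at distance more than $2r$ from the centres during $[j-\ell,j+\ell]$. Times $a<b$ are \emph{linked} if $Df^{b-a}(z_a)\,\mathcal C^u\subset\mathcal C^u$. Linking is transitive, and consecutive clean times are linked.

Given a set of exceptional times, call $m$ \emph{regular} if every interval $[m-i,m+i]$ contains at most $\vartheta_1i$ of them. By the maximal inequality, the number of irregular times is at most $C/\vartheta_1$ times the number of exceptional times. We fix a small absolute constant $\vartheta$, and we take $\eta\ll\vartheta_1\ll\vartheta$. The constants in the next two lemmas do not depend on $r$.

\begin{lem}\label{t:canc}
Let $E_n$ be the set of points that have a vector $v\neq0$ with two properties. For all but $\eta n$ times $j\in[0,n]$, the time $j$ is clean and $v_j\in\mathcal C^s$. For all but $\eta n$ times $j\in[-n,0]$, the time $j$ is clean and $v_j\in\mathcal C^u$. If $n\ge1/r$, then $E_n$ is covered by a union $\hat E_n$ of squares from a grid of mesh $e^{-Cn}$, with area at most $e^{-cn}$.
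\end{lem}

\begin{proof}
Points within $e^{-Cn}$ of $E_n$ satisfy the same conditions, with radius $r$ in place of $2r$ and with cones of slope $2$. We bound the area of the set of such points.

Fix the set of exceptional times. There are at most $e^{C\eta\log(1/\eta)n}$ choices. Fix a horizontal or vertical unit segment, with direction $e$ and parameter $\tau$. Let $\Sigma$ be the set of $\tau$ for which the conditions hold with $v=e^\perp+\sigma e$ and $|\sigma|\le1$. Replace $f$ by $\tilde f$ at all times within $\ell$ of a nonexceptional time. This does not change the orbits of points of $\Sigma$.

\emph{Claim.} There is a constant $R$ such that the following holds for all small $\eps$ and suitable $\vartheta_1=\vartheta_1(\eps)$. Let $\tau_0\in\Sigma$, and let $m,-m'$ be regular times with $m,m'\in[n/10,n/2]$. Suppose that $|v_m|$ and $|v_{-m'}|$ at $\tau_0$ are within a factor $e^\Lambda$ of a number $\rho$. Then every interval of length $R\rho$ containing $\tau_0$ has a subinterval of length $\rho/R$ that misses $\Sigma$.

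If the claim fails, it fails along a sequence with $R\to\infty$ and $\eps\to0$. Put $\tau=\tau_0+\rho\xi$ and $T=\lceil\eps^{-1/2}\rceil$. Take $\vartheta_1$ so small that no time within $2T$ of $m$ is exceptional. Let $\gamma_j(\xi)$ be the image of the segment at time $j$.

For $j\le m$, regularity gives $|v_j|/\rho\asymp K^{(1+O(\vartheta))(m-j)}$. It also shows that the $j$th map has $C^4$ norm at most $CK^{\vartheta(m-j)}$, because an unmodified step is followed by $\ell$ exceptional times. Since $|e_j\wedge v_j|=1$,
\[ |v_j|^{-1}\le|e_j|\le C|v_j|\sum_{i\le j}|v_i|^{-2},\qquad\text{so}\qquad|\gamma_j'(0)|\asymp K^{-(1+O(\vartheta))(m-j)} . \]
The derivative from time $i$ to time $j\le m$ has norm at most $K^{j-i+O(\vartheta)(m-i)}$ along any orbit. Differentiate the recurrence for $\gamma_j$ and use variation of constants. By induction on $j$, for bounded $\xi$,
\[ |\partial^p_\xi\gamma_j|\le CK^{-(p-O(\vartheta))(m-j)},\qquad p=1,\dots,4 . \]
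The bound for $p=2$ shows that the first derivative stays comparable to its value at $\xi=0$.

The growth of $e_j$ forces it into $\mathcal C^u$ before time $m-\frac32T$. So it has slope $O(\eps)$ on $[m-T,m+T]$, where the nonlinearity is also $O(\eps)$. Consequently, for each fixed $i$, the curve $\gamma_{m+i}$ converges to a horizontal line $z_i+c_+K^i\xi\,(1,0)$ with $c_+\neq0$.

Let $\alpha_j$ be the covector $dx$ for $|j-m|\le T$. For earlier $j$, let it be the unit covector dual to $e_j(\tau_0)$. Let $\sigma_j(\xi)$ be the value of $\sigma$ for which $\alpha_j(v_j)=0$. Then $\sigma_0=0$, and preservation of area gives
\[ \sigma_{j+1}-\sigma_j=\pm\frac{\alpha_j\wedge(\alpha_{j+1}\circ Df(\gamma_j))}{\alpha_j(e_j)\,\alpha_{j+1}(e_{j+1})} . \]
For $-T\le j-m<T$ the numerator is $\pm\eps KH_{yy}(\gamma_j)+o(\eps)$ in $C^3$. Divide the terms by $\rho^2$, and consider three ranges of $j$.
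\begin{itemize}
\item For $j<m-T$, the third derivative in $\xi$ is $O(K^{-(m-j)/2})$. These sum to $o(\eps)$.
\item For $m-T\le j<m$, the third derivative is $O(\eps K^{-(m-j)/2})$.
\item For $j\ge m$, the term itself is $O(\eps K^{-(j-m)})$.
\end{itemize}
Hence, modulo quadratic polynomials, $\sigma_{m+T}/(\eps\rho^2)$ converges locally uniformly to a nonzero multiple of
\[ \sum_{i\in\mathbb Z}K^{-2i}H_{yy}\bigl(z_i+c_+K^i\xi\,(1,0)\bigr). \]
Here the quadratic Taylor polynomial is subtracted from each term with $i<0$. The same argument for the past gives a series in $H_{xx}$ along vertical lines.

At points of $\Sigma$ we have $\sigma-\sigma_{m+T}=O(|e_{m+T}|^{-2})=o(\eps\rho^2)$, and likewise for the past. The rescaled set $\Sigma$ becomes dense in a half-line. So on that half-line the two series differ by a quadratic polynomial.

Differentiate three times and convolve with a test function. This gives an identity between absolutely convergent trigonometric series, so their frequency sets agree. Up to sign, these sets are
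\[ c\,\{1,\,3+\sqrt2\}\,K^{\mathbb Z}\qquad\text{and}\qquad c'\,\{1,\,3-\sqrt2\}\,K^{\mathbb Z}. \]
They are different, because $K$ is a unit of $\mathbb Z[\sqrt2]$, while $3\pm\sqrt2$, their product and their quotient are not. This proves the claim.

Now fix $\eps$ and an integer $b\ge3R^2$. Consider the scales $\rho=b^{-j}/R$ between $K^{-0.4n}$ and $K^{-0.2n}$. Let $m$ and $m'$ be the first times at which $|v_m|$ and $|v_{-m'}|$ fall below $\rho$. Each time is used for boundedly many $j$. So, for small $\eta$, both times are regular for at least $cn$ values of $j$.

For these $j$, the $b$-adic interval of length $b^{-j}$ containing $\tau_0$ has a child that misses $\Sigma$. Distribute a unit mass equally among the children that meet $\Sigma$, at every level. Comparing this mass with length gives $|\Sigma|\le(1-1/b)^{cn}$. The constant $c$ does not depend on $\eta$, so for small $\eta$ we can sum over the exceptional sets and integrate over the segments.
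\end{proof}

\begin{lem}\label{t:bridge}
Let $N\ge1/r$. Let $G$ be the set of points for which all but $\eta N$ times in $[0,N]$ are clean and mutually linked. Then, for any Borel sets $A$ and $B$,
\[ |A\cap G\cap f^{-N}B|\le C|A^+|\,|B^+| , \]
where ${}^+$ denotes the $e^{-cN}$-neighbourhood.
\end{lem}

\begin{proof}
Average over triples of times $t_0\le c'N$, $\ t\in[N/3,2N/3]$ and $t_1\ge(1-c')N$, where $c'$ is small compared with $1/\Lambda$. At each point of $G$, at least half of the triples have $t_0,t_1$ nonexceptional and $t$ regular. So we may fix a triple and consider only such points. We count time from $t$, and we replace $f$ by $\tilde f$ for $|j|\le\ell$. This does not affect the orbits considered. The $j$th map then has $C^2$ norm at most $CK^{\vartheta|j|}$.

Let $v(z)$ be the unit vector whose image at time $t_1$ is vertical. At the points considered, $|v_j|\asymp K^{-(1+O(\vartheta))j}$. For two orbits at distances $d_i$, preservation of area gives
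\begin{equation}\label{e:wr}
|v_j\wedge v_j'|\le C\sum_{i\ge j}|v_i|\,|v_i'|\,K^{\vartheta i}d_i .
\end{equation}
Follow the integral curve of $v$ through such a point for a small fixed length $c$. As long as $|v_i'|\le2|v_i|$ and $|v_i|\le2|v_i'|$, we have $d_i\le2c|v_i|$. Then \eqref{e:wr} bounds the angle between $v_j$ and $v_j'$ by $CcK^{-j/2}$. This improves the factor $2$ to $\frac32$, so the bounds hold along the whole curve.

Now take two points on any two such curves. At times that are nonexceptional for both base orbits, both points are moved by $\tilde f$. So $d_i\le CK^{(1+O(\vartheta))i}d_0$, and \eqref{e:wr} with $j=0$ shows that $v$ is Lipschitz on the union of the curves. The curves are nearly vertical. The past gives nearly horizontal curves with the same properties.

Extend both slope fields to Lipschitz fields on a square of small fixed size. Their integral curves give bi-Lipschitz product coordinates. Let $B'$ and $A'$ be the unions of the vertical and of the horizontal curves through the points considered. Then $|A'\cap B'|\le C|A'||B'|$. The modified dynamics preserves area, and it carries $B'$ into $B^+$ and $A'$ into $A^+$. Summing over finitely many squares completes the proof.
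\end{proof}

\begin{proof}[Proof of \eqref{e:goal}]
Let $\gamma=\eta/10$, and choose integers $L\gg w\gg1$. Divide time into $k$-blocks of length $n_k=\lceil1/r\rceil L^k$. We mark some blocks and define sets $D_k$ of dirty times.

\emph{The construction.} Let $D_0=\emptyset$, and mark a $0$-block if it contains a time that is not clean. Consider a maximal run of marked $k$-blocks, starting at time $t$. It is \emph{removable} if three conditions hold:
\begin{itemize}
\item it has at most three blocks;
\item it has $w$ unmarked blocks on each side;
\item $z_t\notin\hat E_{wn_k}$.
\end{itemize}
Its \emph{window} is $[t-wn_k,t+wn_k]$. Let $D_{k+1}$ be the union of $D_k$ and all these windows. For a $(k+1)$-block, let $h$ be the fraction of its times that lie in $D_{k+1}$. Mark the block if it meets a run that is not removable. If it meets no such run but $h>3\gamma$, mark it as well, and call it \emph{saturated}.

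In any stretch of unmarked $k$-blocks, the times outside $D_k$ are clean and mutually linked. This follows by induction. If the first and last such times in a window were not linked, some vector would lie in $\mathcal C^u$ at the first and outside it at the last. This vector would show that $z_t\in E_{wn_k}$. The same conclusion holds in a saturated block.

The mark of a $k$-block and its value of $h$ depend only on the orbit within $n_k$ of the block. They depend on it only through visits to discs and to grid squares of mesh at least $e^{-n_k}$. So, outside a set of area $e^{-n_k}$, they are constant on balls of radius $e^{-C_1n_k}$, where $C_1$ depends only on $\Lambda$. For large $w$, Lemma \ref{t:bridge} therefore applies to events concerning two $k$-blocks at least $w$ blocks apart. The neighbourhoods add an error $O(e^{-n_k})$.

\emph{The quantities to be estimated.} We regard area as probability. For a given $k$-block, define the following.
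\begin{itemize}
\item $u_k$ is the probability that it starts four consecutive marked blocks.
\item $t_k$ is the probability that it ends a run, and $t_k'$ that it ends a run of at least four blocks.
\item $a_k$ is the expectation of $(h-\gamma)_+$ on the event that it is unmarked.
\item $s_k$ is the probability that it is saturated.
\item $g_k$ is the probability that it starts a gap between runs, of length between $w$ and $(w+6)L$.
\item $g_k'$ is the probability that it starts a shorter gap.
\end{itemize}
Put $\Sigma_j=\max_{k\le j}u_k+\sum_{k\le j}(t_k+a_k)$. A $k$-block is marked with probability at most $u_k+3t_k\le3\Sigma_k$. The mean density of $D_k$ is at most $C\sum_{j<k}t_j$. So, by Markov's inequality, $h>\gamma/2$ has probability at most $C\Sigma_k$. In the next estimates we omit errors $O(e^{-cn_k})$.

\emph{Long gaps.} Lemma \ref{t:bridge} gives $g_k\le Ct_k\Sigma_k$.

\emph{Saturation.} Consider a $(k+1)$-block that meets only removable runs. It meets two windows with probability at most $Cg_k$, and some window with probability at most $Ct_k$. Suppose it meets at most one. Then $h\le\bar h+3w/L$, where $\bar h$ is $1/L$ times the sum of the values $h_i$ over its unmarked sub-blocks.

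If $\bar h>\gamma$, at least $L/6$ sub-blocks have $h_j>\gamma/2$. So each sub-block $i$ has such a partner $j$ at distance at least $L/20$, and the stretch between them has dirty fraction below $\eta$. Apply Lemma \ref{t:bridge} to the level sets of $(h_i-\gamma)_+$. It shows that $(\bar h-\gamma)_+$ has expectation at most $Ca_k\Sigma_k$ on this event. Therefore
\[ s_{k+1}\le C(a_k\Sigma_k+g_k),\qquad a_{k+1}\le C(a_k\Sigma_k+t_k). \]

\emph{Short gaps.} A short gap at level $k+1$ may be adjacent to a saturated block. Otherwise it lies between two distinct nonremovable runs at level $k$, and between these there is a gap of at least $w$ blocks. Hence $g'_{k+1}\le C(s_{k+1}+g_k)$.

\emph{Long runs.} Put $e_k=g_k+g_k'+s_{k+1}+e^{-cn_k}$. Outside an event of probability $Ce_k$, four given consecutive $(k+1)$-blocks meet at most one run at level $k$. They are then marked only if they meet this run and it has at least four blocks. If all four are marked, the run covers five given consecutive $k$-blocks, which has probability $u_k-t_k'$. If a marked block is followed by an unmarked one, the run ends in it. Thus
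\[ u_{k+1}\le u_k-t_k'+Ce_k,\qquad t_{k+1}\le Lt_k'+Ce_k . \]

\emph{Conclusion.} Adding these inequalities gives $u_{k+1}+t_{k+1}/L\le u_k+Ce_k$. Sum over $k$ and use the previous estimates. We obtain
\[ \Sigma_{j+1}\le C(\delta+\Sigma_j^2),\qquad\Sigma_0\le C\delta,\qquad\delta=r\ell+\sum_ke^{-cn_k}, \]
with $C$ independent of $r$. For small $r$, induction gives $\Sigma_j\le2C\delta$ for all $j$.

So for every $k$ the first $k$-block is unmarked with probability at least $\frac34$. In that case all but a fraction $3\gamma$ of its times are clean and linked, and $\|Df^{n_k}\|\ge K^{n_k/2}$. The Lyapunov exponent exists almost everywhere, so \eqref{e:goal} follows.
\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:univ}}

Take any sequence $\eps\to0$. Proposition \ref{t:edge} gives a pendulum sequence with edge map \eqref{e:edge}. Suppose that it is not universal. By Proposition \ref{t:split} and Lemma \ref{t:noconn}, relation \eqref{e:conn} holds with $s$ nonconstant. So there is a second pendulum sequence of return maps, whose edge map is an automorphism of $\mathbb C^2$. By the same two results, the second sequence is universal. Then the first is universal too.

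Every sequence $\eps\to0$ thus has a subsequence along which a given Hamiltonian diffeomorphism is approximated. So any given accuracy is achieved for all small $\eps$. The orbits involved stay in $|I-1|\le C\eps$, so their amplitude is $c/\eps+O(1)$.

Transport a small disc of the section $R=0$ along the flow to the section $x=0$. This preserves area and turns a power of $T$ into $\pm P^j$ for some $j\ge1$. If the sign is negative and $j$ is even, we have an iterate of $P$ modulo the symmetry $-\mathrm{id}$; this is the sense in which $\pm P$ is meant in Theorem \ref{t:univ}. This proves that theorem.

Now approximate the map $g_0$ of Proposition \ref{t:rob}. We obtain a compact set, invariant under $\pm P^j$, on which the exponent is positive on a set of positive area. The union of its images under $P$ and $-\mathrm{id}$ is the set $X$ of Theorem \ref{t:main}, for all large $A$. Enlarging $C$ covers the remaining values of $A$.

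Finally, $P$ depends continuously in $C^\infty_{\rm loc}$ on $V\in C^0$, and the hypothesis of Proposition \ref{t:rob} is open. Nonconstant trigonometric polynomials are dense in $C^k$. This proves Corollary \ref{t:cor}. \qed

\section{Summary and Conclusions}\label{s:conc}

For an attractive condensate in any periodic lattice or superlattice, chaotic standing waves have positive measure. They occur in every amplitude range of a fixed width, among the invariant tori of \cite{NPYC}. No parameter value has to be excluded.

The chaotic sets that we find lie inside thin resonant layers, and our proof gives no useful lower bound on their area. We have not shown that the closure of the homoclinic tangle of the central saddle has positive area. That is the more specific form of the conjecture in \cite{NPYC}. In deep lattices the central region also contains stable islands \cite{NST}, so a proof would have to allow for them. For potentials with infinitely many harmonics we obtain an open and dense set, and it remains open whether every nonconstant analytic potential has positive entropy.

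\begin{thebibliography}{99}\small
\bibitem{AA} S. Aubry and G. Abramovici, Chaotic trajectories in the standard map. The concept of anti-integrability, Physica D 43 (1990).
\bibitem{BT} P. Berger and D. Turaev, On Herman's positive entropy conjecture, Adv. Math. 349 (2019).
\bibitem{CET} J. Cary, D. Escande and J. Tennyson, Adiabatic-invariant change due to separatrix crossing, Phys. Rev. A 34 (1986).
\bibitem{bill} Density of positive metric entropy in convex billiards, arXiv:2612.45986.
\bibitem{DZ} R. Dieckerhoff and E. Zehnder, Boundedness of solutions via the twist-theorem, Ann. Scuola Norm. Sup. Pisa 14 (1987).
\bibitem{FS} E. Fontich and C. Sim\'o, Invariant manifolds for near identity differentiable maps and splitting of separatrices; The splitting of separatrices for analytic diffeomorphisms, Ergodic Theory Dynam. Systems 10 (1990).
\bibitem{GM} M. Garrido and P. Mart\'in, Universal dynamics in a family of Celestial Mechanics models, arXiv:2610.09966.
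\bibitem{GL} V. Gelfreich and V. Lazutkin, Splitting of separatrices: perturbation theory and exponential smallness, Russian Math. Surveys 56 (2001).
\bibitem{GTS} S. Gonchenko, D. Turaev and L. Shilnikov, Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps, Nonlinearity 20 (2007).
\bibitem{GRP} B. Grammaticos, A. Ramani and V. Papageorgiou, Do integrable mappings have the Painlev\'e property?, Phys. Rev. Lett. 67 (1991).
\bibitem{Kat} A. Katok, Bernoulli diffeomorphisms on surfaces, Ann. of Math. 110 (1979).
\bibitem{Mos} J. Moser, On invariant curves of area-preserving mappings of an annulus, Nachr. Akad. Wiss. G\"ottingen (1962).
\bibitem{NST} A. Neishtadt, V. Sidorenko and D. Treschev, Stable periodic motions in the problem on passage through a separatrix, Chaos 7 (1997).
\bibitem{NPYC} M. van Noort, M. A. Porter, Y. Yi and S.-N. Chow, Quasiperiodic dynamics in Bose-Einstein condensates in periodic lattices and superlattices, arXiv:math/0405112.
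\bibitem{OAI} OpenAI, Positive metric entropy for the standard map at large parameters, preprint, September 2026, github.com/openai/math.
\bibitem{Pes} Ya. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, Russian Math. Surveys 32 (1977).
\bibitem{Sl} S. Slijep\v{c}evi\'c, Positivity of metric entropy of the standard map at large parameters, arXiv:2611.09361.
\bibitem{Slu} A. Slutskin, Motion of a one-dimensional nonlinear oscillator under adiabatic conditions, Soviet Phys. JETP 18 (1964).
\bibitem{Tre} D. Treschev, Width of stochastic layers in near-integrable two-dimensional symplectic maps, Physica D 116 (1998).
\bibitem{Tur} D. Turaev, Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps, Nonlinearity 16 (2003).
\bibitem{Ush} S. Ushiki, Sur les liaisons-cols des syst\`emes dynamiques analytiques, C. R. Acad. Sci. Paris 291 (1980).
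\end{thebibliography}

\end{document}
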